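\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}

\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Przero}{\mathrm{Pr}_0(\aleph_1,\aleph_1,\aleph_1,\aleph_0)}

\title{S-spaces and short towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\mathfrak p=\aleph_1$ implies $\Przero$ and hence the
existence of an S-space. It follows that, under the P-ideal dichotomy,
S-spaces exist exactly when $\mathfrak p=\aleph_1$. We also obtain a
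first countable S-space from $2^{\aleph_0}<2^{\aleph_1}$, and in every
extension by a Souslin tree.
\end{abstract}

\maketitle

\section{Introduction}

A regular space is called an S-space when each of its subspaces is
separable and yet it fails to be Lindel\"of. It is a strong S-space when
all its finite powers are S-spaces. Early examples of S-spaces came from
a Souslin tree \cite{Rudin} and from CH \cite{HJ}. Todorcevic showed
that consistently there are none \cite{positive}, that there is one if
$\mathfrak b=\aleph_1$ \cite{partition}, and that there are none under
the P-ideal dichotomy (PID) together with $\mathfrak p>\aleph_1$
\cite{dichotomies}. This left open whether the inequality
$\mathfrak p>\aleph_1$ is necessary; see \cite{dichotomies} and General
Problem~2 of \cite{RT}. The natural test case is PFA($S$)[$S$], the
extension of a model of PFA($S$) by the coherent Souslin tree $S$, in
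which PID holds and $\mathfrak p=\aleph_1<\mathfrak b$. Yorioka
\cite{Yorioka} showed that in this extension no S-space topology on
$\omega_1$ has a base in the ground model. Eisworth, Nyikos and Shelah
\cite{ENS} showed that $2^{\aleph_0}<2^{\aleph_1}$, which implies
$\mathfrak p=\aleph_1$, is consistent with there being no locally
compact first countable S-spaces. In the other direction, a model of
PID and $\mathfrak b>\aleph_1$ with an S-space has been announced
\cite{Fields}. We prove in ZFC that if $\mathfrak p=\aleph_1$, then
there is a strong S-space (Theorem~\ref{mainthm}).

The space comes from a coloring that witnesses $\Przero$. Todorcevic
obtained such a coloring, with countably many colors, from
$\mathfrak b=\aleph_1$ \cite{partition}. Whether a tower of height
$\omega_1$ is enough was asked implicitly in \cite[1.5]{partition}; see
\cite[Question~3]{PW}. Strong colorings have been found in particular
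extensions by a coherent Souslin tree \cite{PW,Peng}, but the case of
PFA($S$)[$S$] was left open \cite[Question~1]{Peng}.
Theorem~\ref{coloring} settles these questions about colorings.

We use the S-space tasks of Dow and Shelah \cite{DS}. The main
step in their proof, \cite[Proposition~3.3]{DS}, which goes back to
\cite{positive}, finds inside an uncountable family of finite sets a
single countable subfamily that serves every finite $F$ above some
$\delta<\omega_1$. There a Cohen real makes the subfamily generic
enough, and the purpose is to destroy an S-space. The family we build from
the tower has a similar property (Corollary~\ref{task}). We also use Todorcevic's minimal walks
\cite{pairs}, and Shelah's method of passing from constant to arbitrary
patterns of colors \cite[III, \S4]{Shg}.

Here is the plan of the proof. In Section~2 we use a tower to define a
family $\mathcal U$ of countable sets, together with functions
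$h_\beta$ that record the first member of $\mathcal U$, in a listing
made at stage $\beta$, to contain a given point. In Section~3 we show
that finitely many of the $h_\beta$ can be made constant and large along
a convergent sequence. In Section~4 this is used to stop all the walks
from one finite set to another at a common ordinal, and that gives the
coloring. Section~5 has the S-space. There we also use the forcing of
\cite{DS} to show that every larger regular value of $\mathfrak p$ is
consistent with the absence of S-spaces. In the last section a variant
of the construction gives first countable examples.

\section{Constructing $\mathcal U$}

In Sections 2, 3 and 4 we assume that $\mathfrak p=\aleph_1$. By a
theorem of Rothberger \cite{Rothberger} (see also \cite{Blass}) there is
then a tower $\langle a_\eta:\eta<\omega_1\rangle$, which we fix. Thus
each $a_\eta$ is an infinite subset of $\omega$, the set
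$a_\zeta\setminus a_\eta$ is finite whenever $\eta\le\zeta$, and no
infinite set is almost contained in every $a_\eta$. Define
$x_\xi\in\omega^\omega$ by
\[
 x_\xi(n)=\min(a_\xi\setminus n).
\]
Then $x_\xi(n)\ge n$ for all $n$, and so
\begin{equation}\label{tail}
 \text{if $\eta\le\zeta$, then $x_\zeta(n)\in a_\eta$ for almost all $n$.}
\end{equation}
Here and below, ``almost all'' means all but finitely many.

The maximality of the tower is used only through the next lemma.

\begin{lemma}\label{hit}
Let $\mathcal B$ be a countable family of infinite subsets of $\omega$
and let $G$ be a finite set of finite-to-one functions from $\omega$ to
$\omega$. For all sufficiently large $\eta<\omega_1$, the set
\[
 L_\eta=\{l\in\omega:(\forall g\in G)\ g(l)\notin a_\eta\}
\]
has infinite intersection with every member of $\mathcal B$.
\end{lemma}

\begin{proof}
If $g$ is finite-to-one, then the sets $g^{-1}(\omega\setminus a_\eta)$
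increase mod finite with $\eta$. Every infinite $B\subset\omega$ meets
one of them in an infinite set, since otherwise the infinite set $g[B]$
would be almost contained in every $a_\eta$. Apply this to the members
of $G$ in turn, shrinking $B$ each time. It follows that
$B\cap L_\eta$ is infinite for all sufficiently large $\eta$. Since
$\mathcal B$ is countable, one bound works for all $B\in\mathcal B$.
\end{proof}

\begin{definition}\label{defU}
By recursion on $\beta<\omega_1$ we define a function
$h_\beta:\beta\to\omega$ and, for all $\eta<\omega_1$, a set
$U_{\beta,\eta}\subset\beta$. For $\beta=0$ these are empty. Let
$\beta>0$.
\begin{enumerate}
\item Put $\mathcal U_\beta=\{\{\xi\}:\xi<\beta\}\cup
 \{U_{\gamma,\eta}:\gamma,\eta<\beta\}$. List this countable cover of
 $\beta$ as $\langle W^\beta_m:m\in\omega\rangle$, with repetitions
 allowed.
\item For $\xi<\beta$, let $h_\beta(\xi)$ be the least $m$ with
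 $\xi\in W^\beta_m$.
\item For $\eta<\omega_1$, let
 $U_{\beta,\eta}=\{\xi<\beta: x_\xi(h_\beta(\xi))\notin a_\eta\}$.
\end{enumerate}
Finally, $\mathcal U=\bigcup\{\mathcal U_\beta:0<\beta<\omega_1\}$.
\end{definition}

\begin{proposition}\label{basic}
Let $0<\beta<\omega_1$.
\begin{enumerate}
\item The function $h_\beta$ is bounded on each member of
 $\mathcal U_\beta$.
\item For each $m$, the set $\{\xi<\beta:h_\beta(\xi)\le m\}$ is a
 finite union of members of $\mathcal U_\beta$.
\item If $\beta$ is a limit, then $h_\beta(\xi)\to\infty$ as
 $\xi\to\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set in (2) is $W^\beta_0\cup\dots\cup W^\beta_m$, which gives (1)
and (2). If $\beta$ is a limit, then every member of $\mathcal U_\beta$
is bounded in $\beta$, so (3) follows from (2).
\end{proof}

We also fix a sequence $\langle C_\nu:0<\nu<\omega_1\rangle$ such that
$C_{\nu+1}=\{\nu\}$ and, for limit $\nu$, the set $C_\nu$ is cofinal in
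$\nu$ with order type $\omega$.

\section{An S-space task from a tower}

For $1\le r<\omega$, an \emph{$r$-family} is an uncountable pairwise
disjoint subfamily of $[\omega_1]^r$. We identify $H\in[\omega_1]^r$
with its increasing enumeration $\langle H(i):i<r\rangle$, and we write
$x_H$ for the point $\langle x_{H(i)}:i<r\rangle$ of the second
countable space $(\omega^\omega)^r$.

\begin{definition}
Let $\mathcal H$ be an $r$-family. An open set
$O\subset(\omega^\omega)^r$ is \emph{relevant} if $x_H\in O$ for some
$H\in\mathcal H$. We say that $\mathcal H$ is \emph{condensed} if each
relevant $O$ contains $x_H$ for uncountably many $H\in\mathcal H$. A
subfamily $\mathcal D\subset\mathcal H$ is \emph{dense} if each relevant
$O$ contains $x_H$ for infinitely many $H\in\mathcal D$.
\end{definition}

By second countability, every $r$-family becomes condensed after
countably many of its members are removed. We first find dense
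subfamilies inside single members of $\mathcal U$.

\begin{lemma}\label{dense}
Let $\mathcal H$ be a condensed $r$-family. There is a cub
$E\subset\omega_1$ of limit ordinals such that, for each $\alpha\in E$,
there are an ordinal $\eta_\alpha$ with $\alpha\le\eta_\alpha<\omega_1$
and a dense $\mathcal H_\alpha\subset\mathcal H$ satisfying
\begin{enumerate}
\item $H\subset U_{\alpha,\eta_\alpha}$ for all $H\in\mathcal H_\alpha$,
\item for each $\gamma<\alpha$, almost all $H\in\mathcal H_\alpha$ have
 $\min H>\gamma$,
\item $x_\xi(|C_\alpha\cap\xi|)\notin a_{\eta_\alpha}$ for all
 $\xi\in\bigcup\mathcal H_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\langle O_l:l\in\omega\rangle$ list the relevant members of a
countable base, each of them infinitely often. For all $l\in\omega$ and
$\gamma<\omega_1$ there is an $H\in\mathcal H$ with $x_H\in O_l$ and
$\min H>\gamma$. Let $E$ be the cub of limit ordinals $\alpha$ such
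that, for all $l$ and all $\gamma<\alpha$, some such $H$ is a subset of
$\alpha$.

Fix $\alpha\in E$. Choose distinct $H_l\in\mathcal H$ so that
$H_l\subset\alpha$, $x_{H_l}\in O_l$, and $\min H_l\to\alpha$. For each
$i<r$ consider the two functions
\[
 l\mapsto x_{H_l(i)}\bigl(h_\alpha(H_l(i))\bigr)
 \quad\text{and}\quad
 l\mapsto x_{H_l(i)}\bigl(|C_\alpha\cap H_l(i)|\bigr).
\]
By Proposition~\ref{basic}(3) and the inequality $x_\xi(n)\ge n$, these
$2r$ functions tend to infinity. Apply Lemma~\ref{hit} to them and to
the sets $\{l:O_l=O_j\}$, $j\in\omega$. Take $\eta_\alpha\ge\alpha$
sufficiently large and let
$\mathcal H_\alpha=\{H_l:l\in L_{\eta_\alpha}\}$.
\end{proof}

The next lemma is the main step. The ordinal $\delta$ and the countable
families $\mathcal H_{\alpha_k}$ are fixed before $F$ is given.

\begin{lemma}\label{key}
Let $\mathcal H$, $E$, $\eta_\alpha$ and $\mathcal H_\alpha$ be as in
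Lemma~\ref{dense}. Let $\langle\alpha_k:k\in\omega\rangle$ be a sequence
in $E$ with $\eta_{\alpha_k}<\alpha_{k+1}$ for all $k$, and let $\delta$
be its supremum. Suppose that $K\in\mathcal H$, that $F$ is a finite
subset of $[\delta,\min K)$, and that $m\in\omega$. Then there are
$k\in\omega$ and a one-to-one sequence $\langle H_l:l\in\omega\rangle$
in $\mathcal H_{\alpha_k}$ such that
\begin{enumerate}
\item $x_{H_l}\to x_K$,
\item for all $i<r$ and $\beta\in F$, the value $h_\beta(H_l(i))$ is
 independent of $l$ and greater than $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=[\delta,\min K)$. For each $k$, use the density of
$\mathcal H_{\alpha_k}$ to choose a one-to-one sequence
$\langle H^k_l:l\in\omega\rangle$ in $\mathcal H_{\alpha_k}$ with
$x_{H^k_l}\to x_K$. All its terms are subsets of
$U_{\alpha_k,\eta_{\alpha_k}}$. For every $\beta\in I$ this set belongs
to $\mathcal U_\beta$, so $h_\beta$ is bounded on it. Since $I$ is
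countable, we may pass to a diagonal subsequence and assume that, for
all $i<r$ and $\beta\in I$, there is an integer $n_k(i,\beta)$ with
\[
 h_\beta(H^k_l(i))=n_k(i,\beta)\quad\text{for almost all $l$.}
\]

\begin{claim}\label{escape}
For all $i<r$ and $\beta\in I$, $n_k(i,\beta)\to\infty$ as
$k\to\infty$.
\end{claim}

\begin{proof}[Proof of Claim]
Fix $i$. Say that $W\subset\omega_1$ is \emph{avoided} if, for almost
all $k$, we have $H^k_l(i)\notin W$ for almost all $l$. A finite union
of avoided sets is avoided. We use induction on $\beta\in I$. By
Proposition~\ref{basic}(2), it is enough to show that each
$W\in\mathcal U_\beta$ is avoided.

If $W\cap\delta$ is bounded in $\delta$, then $W$ is avoided by
Lemma~\ref{dense}(2), because $\alpha_k\to\delta$. This covers the
singletons and the sets $U_{\gamma,\eta}$ with $\gamma<\delta$.

Otherwise $W=U_{\gamma,\eta}$, where $\delta\le\gamma<\beta$ and
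$\eta<\beta$. Write $n_k=n_k(i,\gamma)$. By the inductive hypothesis,
$n_k\to\infty$. Since $\eta<K(i)$, it follows from \eqref{tail} that
$x_{K(i)}(n_k)\in a_\eta$ for almost all $k$. Fix such a $k$. For almost
all $l$, the ordinal $\xi=H^k_l(i)$ satisfies
\[
 x_\xi(h_\gamma(\xi))=x_\xi(n_k)=x_{K(i)}(n_k)\in a_\eta,
\]
and so $\xi\notin U_{\gamma,\eta}$. Thus $W$ is avoided.
\end{proof}

Choose $k$ so that $n_k(i,\beta)>m$ for all $i<r$ and $\beta\in F$. A
tail of $\langle H^k_l:l\in\omega\rangle$ is as required.
\end{proof}

As in \cite[Definition~3.2]{DS}, an \emph{S-space task} is a family
$\{T_\xi:\xi<\omega_1\}$ of countable subsets of $\omega_1$, with
$\xi\in T_\xi$, such that each uncountable subset of $\omega_1$ has a
countable subset that cannot be covered by finitely many of the $T_\xi$.

\begin{corollary}\label{task}
Each $r$-family $\mathcal H$ has a countable subfamily $\mathcal D$ such
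that every finite union of members of $\mathcal U$ is disjoint from some
$H\in\mathcal D$. In particular, if
$\mathcal U=\{W_\xi:\xi<\omega_1\}$, then the sets $W_\xi\cup\{\xi\}$
form an S-space task.
\end{corollary}

\begin{proof}
We may assume that $\mathcal H$ is condensed. With the notation of
Lemma~\ref{key}, let $\mathcal D=\bigcup_k\mathcal H_{\alpha_k}$. A
finite union of members of $\mathcal U$ is contained in
$\{\xi<\beta:h_\beta(\xi)\le m\}$ for some $\beta\ge\delta$ and some
$m$. Apply the lemma with $F=\{\beta\}$ and any $K\in\mathcal H$ with
$\min K>\beta$.
\end{proof}

\begin{remark}
This is the property obtained by forcing in
\cite[Proposition~3.3]{DS}, for finite sets separated by a generic cub.
For $\mathcal U$ it holds outright. The coloring will use the extra
information in Lemma~\ref{key}, that the $h_\beta$ are constant along a
convergent sequence.
\end{remark}

\section{Building the coloring}

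For $\xi<\beta<\omega_1$, the walk from $\beta$ to $\xi$ \cite{pairs} is
the sequence $\beta=\beta_0>\dots>\beta_n=\xi$ given by
$\beta_{j+1}=\min(C_{\beta_j}\setminus\xi)$. We put
$\Tr(\xi,\beta)=\{\beta_j:j<n\}$.

Suppose that $\alpha<\beta$ and that $\alpha$ is a limit. For each
$\nu\in\Tr(\alpha,\beta)$ the set $C_\nu\cap\alpha$ is finite. If
$\xi<\alpha$ is above all of these finite sets, then the walk from
$\beta$ to $\xi$ begins with the walk from $\beta$ to $\alpha$. So, for
all sufficiently large $\xi<\alpha$,
\begin{equation}\label{walk}
\begin{gathered}
 \Tr(\xi,\beta)\setminus\alpha=\Tr(\alpha,\beta)\cup\{\alpha\},\\
 C_\nu\cap\xi=C_\nu\cap\alpha\quad\text{for all }\nu\in\Tr(\alpha,\beta).
\end{gathered}
\end{equation}

\begin{definition}
For $\xi<\beta<\omega_1$, let $d(\xi,\beta)$ be the largest
$\nu\in\Tr(\xi,\beta)$ such that
\begin{equation}\label{stop}
 x_\xi\bigl(\max\{h_\beta(\xi),|C_\nu\cap\xi|\}\bigr)\notin a_\beta.
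\end{equation}
If there is no such $\nu$, let $d(\xi,\beta)=0$.
\end{definition}

\begin{lemma}\label{constant}
Let $\mathcal H$ be an $r$-family and let $S\subset\omega_1$ be
stationary. There is a $\delta<\omega_1$ such that, for every finite
$F\subset\omega_1\setminus\delta$, there are $H\in\mathcal H$ and
$\alpha\in S$ with $H\subset\delta$ and $d(\xi,\beta)=\alpha$ for all
$\xi\in H$ and $\beta\in F$.
\end{lemma}

\begin{proof}
We may assume that $\mathcal H$ is condensed. Apply Lemma~\ref{dense},
choose $\alpha_k\in S\cap E$ with $\eta_{\alpha_k}<\alpha_{k+1}$ for all
$k$, and let $\delta=\sup_k\alpha_k$.

Given $F$, choose $K\in\mathcal H$ with $F\subset\min K$. By
\eqref{tail} there is an $m$ such that
\begin{equation}\label{threshold}
 x_{K(i)}(n)\in a_\beta
 \quad\text{for all $i<r$, $\beta\in F$ and $n>m$.}
\end{equation}
Let $k$ and $\langle H_l:l\in\omega\rangle$ be given by
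Lemma~\ref{key}, and put $\alpha=\alpha_k$. Fix $i<r$ and $\beta\in F$,
and write $\xi_l=H_l(i)$. There are only finitely many pairs
$(i,\beta)$, so it suffices to show that $d(\xi_l,\beta)=\alpha$ for
almost all $l$.

Let $n>m$ be the constant value of $h_\beta(\xi_l)$. By
Lemma~\ref{dense}(2) we have $\xi_l\to\alpha$, so \eqref{walk} holds for
almost all of the $\xi_l$. It remains to test \eqref{stop} at the
members of the finite set $\Tr(\alpha,\beta)\cup\{\alpha\}$.

First let $\nu\in\Tr(\alpha,\beta)$, and put
$n_\nu=\max\{n,|C_\nu\cap\alpha|\}$. For almost all $l$, the left side
of \eqref{stop} at $\xi=\xi_l$ is
$x_{\xi_l}(n_\nu)=x_{K(i)}(n_\nu)$. By \eqref{threshold} this is in
$a_\beta$, so \eqref{stop} fails at $\nu$.

Now let $\nu=\alpha$. Since $|C_\alpha\cap\xi_l|\to\infty$, for almost
all $l$ the left side of \eqref{stop} is
$x_{\xi_l}(|C_\alpha\cap\xi_l|)$. These numbers tend to infinity, and by
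Lemma~\ref{dense}(3) none of them is in $a_{\eta_\alpha}$. The set
$a_\beta\setminus a_{\eta_\alpha}$ is finite because
$\eta_\alpha<\delta\le\beta$. So \eqref{stop} holds at $\alpha$ for
almost all $l$, as required.
\end{proof}

The principle $\Przero$ says that there is a coloring
$c:[\omega_1]^2\to\omega_1$ such that, for every $r$-family $\mathcal H$
and every $\sigma:r\times r\to\omega_1$, there are $H,K\in\mathcal H$
with $\max H<\min K$ and $c(H(i),K(j))=\sigma(i,j)$ for all $i,j<r$. We
obtain a little more.

\begin{theorem}\label{coloring}
If $\mathfrak p=\aleph_1$, then there is a $c:[\omega_1]^2\to\omega_1$
with the following property. For every $r$-family $\mathcal H$, every
$1\le s<\omega$ and every $\sigma:r\times s\to\omega_1$, there is a
$\delta<\omega_1$ such that for each $F\in[\omega_1\setminus\delta]^s$
there is an $H\in\mathcal H$ with $H\subset\delta$ and
\[
 c(H(i),F(j))=\sigma(i,j)\quad\text{for all $i<r$ and $j<s$.}
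\]
In particular, $\Przero$ holds.
\end{theorem}

\begin{proof}
Fix distinct $z_\xi\in2^\omega$ for $\xi<\omega_1$. There are $\aleph_1$
functions $\varphi:2^n\times2^n\to\omega_1$, with $n$ ranging over
$\omega$. Partition $\omega_1$ into stationary sets $S_\varphi$ indexed
by these functions. For $\xi<\beta$, take the
$\varphi:2^n\times2^n\to\omega_1$ with $d(\xi,\beta)\in S_\varphi$ and
let
\[
 c(\xi,\beta)=\varphi(z_\xi{\restriction}n,z_\beta{\restriction}n).
\]

Let $\mathcal H$ and $\sigma$ be given. There is an $n_0$ such that, for
uncountably many $H\in\mathcal H$, the sequences
$z_{H(i)}{\restriction}n_0$ $(i<r)$ are distinct. So for each $n\ge n_0$
we can fix distinct $u^n_0,\dots,u^n_{r-1}\in2^n$ such that
\[
 \mathcal H^n=\{H\in\mathcal H:(\forall i<r)\
 z_{H(i)}{\restriction}n=u^n_i\}
\]
is uncountable. For each $n\ge n_0$ and each one-to-one sequence
$\vec v=\langle v_j:j<s\rangle$ in $2^n$, choose a
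$\varphi:2^n\times2^n\to\omega_1$ with $\varphi(u^n_i,v_j)=\sigma(i,j)$
for all $i,j$. Let $\delta(n,\vec v)$ be given by Lemma~\ref{constant}
for $\mathcal H^n$ and $S_\varphi$, and let $\delta$ be the supremum of
these countably many ordinals.

Given $F\in[\omega_1\setminus\delta]^s$, take $n\ge n_0$ so large that
the sequences $v_j=z_{F(j)}{\restriction}n$ are distinct. Let $\varphi$
be the function chosen for $n$ and $\vec v$. There is an
$H\in\mathcal H^n$ such that $H\subset\delta$ and $d$ maps $H\times F$
into $S_\varphi$. Then
$c(H(i),F(j))=\varphi(u^n_i,v_j)=\sigma(i,j)$.

For the last assertion, take $s=r$ and $F\in\mathcal H$.
\end{proof}

\begin{remark}
Forcing with a Souslin tree adds a tower of height $\omega_1$ (see
\cite{PW}). So $\Przero$ holds in every such extension, and in
particular under PFA($S$)[$S$].
\end{remark}

\section{S-spaces and the value of $\mathfrak p$}

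We now drop the standing assumption that $\mathfrak p=\aleph_1$. The
next two facts are standard, and we include proofs for completeness.

\begin{lemma}\label{criterion}
Let $X$ be $\omega_1$ with a regular locally countable topology. Suppose
that, for every $r$, each $r$-family $\mathcal H$ has a member $K$ that
lies in the closure in $X^r$ of $\{H\in\mathcal H:H\subset\min K\}$.
Then $X$ is a strong S-space.
\end{lemma}

\begin{proof}
Each $X^n$ is uncountable and locally countable, so it is not
Lindel\"of. If $X^n$ is not hereditarily separable, then it contains a
sequence $\langle w_\rho:\rho<\omega_1\rangle$ in which no term is in
the closure of the earlier terms. By the $\Delta$-system lemma we may
assume that the range of $w_\rho$ is $R\cup H_\rho$, where
$|H_\rho|=r\ge1$ and $\max H_{\rho'}<\min H_\rho$ for $\rho'<\rho$. We
may also assume that, for each $j<n$, the coordinate $w_\rho(j)$ is
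either a fixed member of $R$ or is $H_\rho(i_j)$ for a fixed $i_j$. Then
a single continuous map from $X^r$ to $X^n$ sends each $H_\rho$ to
$w_\rho$. By hypothesis some $H_\rho$ is in the closure of the earlier
ones. The same is then true of $w_\rho$, a contradiction.
\end{proof}

\begin{proposition}\label{space}
$\Przero$ implies that there is a strong S-space.
\end{proposition}

\begin{proof}
Let $c$ be a witness and put
$B_\beta=\{\beta\}\cup\{\xi<\beta:c(\xi,\beta)=1\}$. These sets and
their complements generate a zero-dimensional, Hausdorff, locally
countable topology on $\omega_1$.

Suppose that the hypothesis of Lemma~\ref{criterion} fails for
$\mathcal H$. For each $K\in\mathcal H$ there is then a finite
$F_K\supset K$ such that no $H\in\mathcal H$ with $H\subset\min K$
satisfies
\begin{equation}\label{agree}
 H(i)\in B_\beta\iff K(i)\in B_\beta
 \qquad(i<r,\ \beta\in F_K).
\end{equation}
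Shrink $\mathcal H$ so that the $F_K$ form a $\Delta$-system with root
$R$, and so that each $E_K=F_K\setminus R$ includes $K$ and has a fixed
size $s$. Shrink it again so that the following do not depend on $K$:
the position of $K$ in $E_K$, the truth values of $K(i)\in B_\beta$ for
$\beta\in R$, and the truth values $\sigma(i,j)\in\{0,1\}$ of
$E_K(i)\in B_{E_K(j)}$ for $i,j<s$. There are $H,K\in\mathcal H$ with
$\max E_H<\min E_K$ and $c(E_H(i),E_K(j))=\sigma(i,j)$ for all $i,j<s$.
This pair satisfies \eqref{agree}, a contradiction.
\end{proof}

Theorem~\ref{coloring} and Proposition~\ref{space} give our main result.

\begin{theorem}\label{mainthm}
If $\mathfrak p=\aleph_1$, then there is a strong S-space.
\end{theorem}

So if there are no S-spaces, then $\mathfrak p>\aleph_1$. By well-known
facts about $\mathfrak p$ \cite{Blass}, it follows that
$\mathrm{MA}_{\aleph_1}$ holds for $\sigma$-centered posets and that
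$2^{\aleph_1}=\mathfrak c$.

\begin{corollary}
Under PID, the following are equivalent:
\begin{enumerate}
\item $\mathfrak p>\aleph_1$,
\item there are no S-spaces,
\item there are no strong S-spaces,
\item $\Przero$ fails.
\end{enumerate}
\end{corollary}

\begin{proof}
That (1) implies (2) under PID is Todorcevic's theorem
\cite{dichotomies}, and (2) clearly implies (3).
Proposition~\ref{space} shows that (3) implies (4), and
Theorem~\ref{coloring} shows that (4) implies (1).
\end{proof}

We next check that $\aleph_1$ cannot be replaced by any other value in
Theorem~\ref{mainthm}. This is a routine variation of the model in
\cite{DS}. For an S-space task $\mathcal T=\{T_\xi:\xi<\omega_1\}$ and a
cub $C$, let $Q(\mathcal T,C)$ consist of the finite $H\subset\omega_1$
such that any $\xi<\eta$ in $H$ satisfy $\xi\notin T_\eta$,
$\eta\notin T_\xi$ and $C\cap(\xi,\eta]\ne\emptyset$. It is ordered by
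reverse inclusion. If it is ccc, then some condition forces that the
union of the generic filter is uncountable.

\begin{proposition}[{\cite[Section~2 and Lemma~4.2]{DS}}]\label{DSprop}
Assume GCH and let $\kappa>\aleph_2$ be regular. There is a proper
$\aleph_2$-cc poset $P_\kappa\subset H(\kappa)$ with the following
property. Let $P_{\kappa+\nu}$ be $P_\kappa$ followed by a finite
support iteration, of length $\nu<\kappa$, of ccc posets with names in
$H(\kappa)$. If $P_{\kappa+\nu}$ forces that $\dot{\mathcal T}$ is an
S-space task, then there is a name $\dot C$ for a cub such that
$P_{\kappa+\nu}$ forces $Q(\dot{\mathcal T},\dot C)$ to be ccc.
\end{proposition}

\begin{theorem}
Assume GCH, and let $\aleph_1<\mu\le\kappa$ be regular cardinals with
$\kappa>\aleph_2$. In some cardinal preserving extension there are no
S-spaces, $\mathfrak p=\mathfrak b=\mu$ and $\mathfrak c=\kappa$.
\end{theorem}

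\begin{proof}
Follow $P_\kappa$ by a finite support iteration, of length $\kappa$, of
ccc posets whose underlying sets are ordinals less than $\mu$. By the
$\aleph_2$-cc their names can be taken in $H(\kappa)$. The first $\mu$
iterands add Cohen reals $e_\alpha\in\omega^\omega$ $(\alpha<\mu)$; if
$\mu=\kappa$ we omit this part. From then on a bookkeeping function
presents each name in $H(\kappa)$ cofinally often. If the name gives an
S-space task $\mathcal T$, we force with a ccc $Q(\mathcal T,C)$ from
Proposition~\ref{DSprop}, below a condition that makes the generic set
uncountable. If it gives a filter base of fewer than $\mu$ infinite
subsets of $\omega$, we add a pseudo-intersection with the usual
$\sigma$-centered poset, which has size less than $\mu$. Otherwise we
add a Cohen real. In the final model $\mathfrak c=\kappa$ and
$\mathfrak p\ge\mu$.

Suppose that this model has an S-space. Passing to a subspace, we may
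take it to be $\omega_1$ with all initial segments open. Choose open
sets $T_\xi\ni\xi$ with countable closures. They form an S-space task,
since a countable dense subset of an uncountable set cannot be covered
by finitely many of them. This family appears at some intermediate
stage, and from then on it is a task, because being a task is downward
absolute. So some iterand added an uncountable $D$ with
$D\cap T_\xi=\{\xi\}$ for all $\xi\in D$. Then $D$ is discrete, a
contradiction.

It remains to see that $\mathfrak b\le\mu$ when $\mu<\kappa$. We show by
induction on the stage, starting when the $e_\alpha$ have been added,
that every real eventually dominates fewer than $\mu$ of them. This is
clear at the start, and no new reals appear at limits of uncountable
cofinality. If it fails at another stage, then there is an
$A\in[\mu]^\mu$ such that $\{e_\alpha(n):\alpha\in A\}$ is finite for
every $n$. At a successor stage, or at a limit of countable cofinality,
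$A$ is the union of fewer than $\mu$ sets from earlier stages. One of
these has size $\mu$, contrary to the inductive hypothesis.
\end{proof}

\section{First countable S-spaces}

If $\mathfrak b=\aleph_1$, then there is an S-space that is locally
compact and first countable \cite{partition}. By \cite{ENS}, such a
space cannot be obtained from $2^{\aleph_0}<2^{\aleph_1}$, and so it
cannot be obtained from $\mathfrak p=\aleph_1$. This leaves two
questions about first countability alone. We do not know the answer to
the first, and we show that the answer to the second is yes.

\begin{question}
Does $\mathfrak p=\aleph_1$ imply that there is a first countable
S-space?
\end{question}

\begin{question}
Does $2^{\aleph_0}<2^{\aleph_1}$ imply that there is a first countable
S-space?
\end{question}

We repeat the construction of Section~2, with a single choice between
two sets at each stage in place of the tower. The symbols
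$\mathcal U_\beta$ and $h_\beta$ now have new meanings. The sets
$V_\beta$ below are modeled on the neighborhoods in \cite{partition}.
Fix an almost disjoint family $\{b_\beta:\beta<\omega_1\}$ of infinite
subsets of $\omega$, and let $\langle b_\beta(n):n\in\omega\rangle$ be
the increasing enumeration of $b_\beta$.

\begin{definition}\label{defX}
Let $g\in2^{\omega_1}$. By recursion on $\beta<\omega_1$ we define the
following, making all choices by a fixed well-ordering of $H(\aleph_1)$.
\begin{enumerate}
\item $\mathcal U_\beta=\{U_\gamma,V_\gamma:\gamma<\beta\}$, which is a
 cover of $\beta$. The function $h_\beta:\beta\to\omega$ is obtained
 from a listing of $\mathcal U_\beta$ as in Definition~\ref{defU}(2).
\item $y_\beta\in2^\omega$ is different from all $y_\xi$, $\xi<\beta$.
 For each $\gamma\le\beta$ it satisfies
 $y_\beta(b_\gamma(n))\ne g(\gamma)$ for almost all $n$.
\item $U_\beta=\{\xi<\beta:y_\xi(b_\beta(h_\beta(\xi)))=g(\beta)\}$.
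\item $V_\beta=\{\beta\}\cup\{\xi<\beta:
 y_\xi{\restriction}h_\beta(\xi)=y_\beta{\restriction}h_\beta(\xi)\}$.
\end{enumerate}
For $t\in2^{<\omega}$ let $[t]=\{\xi:t\subset y_\xi\}$. The space $X_g$
is $\omega_1$ with the topology generated by the sets $[t]$, $U_\beta$,
$V_\beta$ and their complements.
\end{definition}

The choice in (2) is possible. The sets $b_\gamma$,
$\gamma\le\beta+1$, become pairwise disjoint once a finite set is
removed from each, and $y_\beta$ is unconstrained on what is left of
$b_{\beta+1}$. Parts (1) and (2) of Proposition~\ref{basic} remain true.
Note that $h_\beta$ and $\langle y_\xi:\xi<\beta\rangle$ depend only on
$g{\restriction}\beta$. The space $X_g$ is zero-dimensional, Hausdorff
and locally countable.

\begin{lemma}\label{base}
The space $X_g$ is first countable. A base at $\zeta$ is formed by the
sets $(V_\zeta\cap[y_\zeta{\restriction}n])\setminus W$, where
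$n\in\omega$ and $W$ is a finite union of members of
$\mathcal U_\zeta\cup\{U_\zeta\}$.
\end{lemma}

\begin{proof}
Let $\mathcal A_\beta$ be the algebra of subsets of $\omega_1$ generated
by the sets $[t]$ and the members of $\mathcal U_\beta$. We show by
induction on $\beta>\zeta$ that every member of $\mathcal A_\beta$ that
contains $\zeta$ includes one of the listed sets. This is clear for
$\beta=\zeta+1$ and at limits. To pass from $\beta$ to $\beta+1$, let
$n=h_\beta(\zeta)$ and
\[
 B=h_\beta^{-1}(n)\cap[y_\zeta{\restriction}(b_\beta(n)+1)].
\]
Then $\zeta\in B\in\mathcal A_\beta$. Since $b_\beta(n)\ge n$, each of
$U_\beta$ and $V_\beta$ either includes $B$ or is disjoint from it. So
every member of $\mathcal A_{\beta+1}$ that contains $\zeta$ includes a
member of $\mathcal A_\beta$ that contains $\zeta$.
\end{proof}

Write $y_H=\langle y_{H(i)}:i<r\rangle$ for $H\in[\omega_1]^r$. For
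$Z\subset(2^\omega)^r$, call $\mathcal D\subset[\omega_1]^r$
\emph{$Z$-large} if the closure of $\{y_H:H\in\mathcal D\}$ includes a
non-empty relatively open subset of $\overline Z$. If a $Z$-large family
is split into two pieces, then one of them is $Z$-large.

\begin{definition}
The function $g$ is \emph{good} if, whenever $i<r$,
$Z\subset(2^\omega)^r$ is countable, and
$\mathcal D\subset[\omega_1]^r$ is countable and $Z$-large, there is a
$\beta$ such that $\{H\in\mathcal D:H(i)\in U_\beta\}$ is $Z$-large.
\end{definition}

The following counting argument is a simple case of the weak diamond of
Devlin and Shelah \cite{DevSh}.

\begin{lemma}\label{good}
Suppose that $2^{\aleph_0}<2^{\aleph_1}$, or that some inner model $M$
of ZFC contains all the reals but not all the subsets of $\omega_1$. In
the second case take the almost disjoint family and the well-ordering
from $M$. Then there is a good $g$.
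\end{lemma}

\begin{proof}
Suppose that $i$, $Z$ and $\mathcal D$ witness that $g$ is not good, and
choose $\gamma<\omega_1$ with $\bigcup\mathcal D\subset\gamma$. For
$\beta\ge\gamma$, the two families
\[
 \{H\in\mathcal D:y_{H(i)}(b_\beta(h_\beta(H(i))))=\epsilon\}
 \qquad(\epsilon=0,1)
\]
partition $\mathcal D$ and are determined by $g{\restriction}\beta$. At
least one of them is $Z$-large, and the one with $\epsilon=g(\beta)$ is
not. So $g$ can be recovered by recursion from the hereditarily
countable object $(g{\restriction}\gamma,i,Z,\mathcal D)$. Hence at most
$2^{\aleph_0}$ functions fail to be good. In the second case
$H(\aleph_1)\subset M$ and the recursion can be carried out in $M$, so
every $g\in2^{\omega_1}\setminus M$ is good.
\end{proof}

\begin{theorem}
If $2^{\aleph_0}<2^{\aleph_1}$, then there is a first countable strong
S-space. There is also one in every forcing extension that adds a subset
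of $\omega_1$ without adding reals. This applies to extensions by a
Souslin tree, and so to PFA($S$)[$S$].
\end{theorem}

\begin{proof}
By Lemma~\ref{good} there is a good $g$. In view of Lemma~\ref{base}, it
is enough to verify the hypothesis of Lemma~\ref{criterion} for $X_g$.
Let $\mathcal H$ be an $r$-family. We may assume that it is condensed,
now with respect to the points $y_H$. Let $Z$ be a countable dense
subset of $\{y_H:H\in\mathcal H\}$.

For each $\gamma<\omega_1$ there is a countable $Z$-large subfamily of
$\mathcal H$ whose members are disjoint from $\gamma$. Applying goodness
once for each $i<r$, we shrink it to a $Z$-large family
$\mathcal D_\gamma$ whose union is covered by finitely many of the sets
$U_\beta$. There is a basic open set $O$ that meets $\overline Z$ such
that, for uncountably many $\gamma$, the closure of
$\{y_H:H\in\mathcal D_\gamma\}$ includes $O\cap\overline Z$. Choose an
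increasing sequence $\langle\gamma_k:k\in\omega\rangle$ of such ordinals
so that the finitely many sets covering $\bigcup\mathcal D_{\gamma_k}$
belong to $\mathcal U_{\gamma_{k+1}}$. Let $\delta=\sup_k\gamma_k$. As
$\mathcal H$ is condensed, there is a $K\in\mathcal H$ with $y_K\in O$
and $\min K\ge\delta$.

For each $k$ choose a sequence $\langle H^k_l:l\in\omega\rangle$ in
$\mathcal D_{\gamma_k}$ with $y_{H^k_l}\to y_K$. For $\beta\ge\delta$,
the function $h_\beta$ is bounded on $\bigcup\mathcal D_{\gamma_k}$. So,
as in Lemma~\ref{key}, we may assume that for all $i<r$ and
$\delta\le\beta\le\max K$, the sequence
$\langle h_\beta(H^k_l(i)):l\in\omega\rangle$ has an eventual value
$n_k(i,\beta)$. Fix $i<r$, put $\zeta=K(i)$, and define avoided sets as
in the proof of Claim~\ref{escape}.

\begin{claim}
The sets $U_\beta$ for $\beta\le\zeta$, the sets $V_\beta$ for
$\beta<\zeta$, and the complement of $V_\zeta$ are all avoided.
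\end{claim}

\begin{proof}[Proof of Claim]
We use induction on $\beta\le\zeta$. If $\beta<\delta$, then $U_\beta$
and $V_\beta$ are subsets of $\gamma_k$ for almost all $k$, so they are
avoided. Let $\delta\le\beta\le\zeta$. By the inductive hypothesis all
members of $\mathcal U_\beta$ are avoided, and therefore
$n_k=n_k(i,\beta)$ tends to infinity. For each $k$ and almost all $l$,
the ordinal $\xi=H^k_l(i)<\beta$ satisfies
\[
 h_\beta(\xi)=n_k,\qquad
 y_\xi(b_\beta(n_k))=y_\zeta(b_\beta(n_k)),\qquad
 y_\xi{\restriction}n_k=y_\zeta{\restriction}n_k.
\]
By Definition~\ref{defX}(2), $y_\zeta(b_\beta(n_k))\ne g(\beta)$ for
almost all $k$. So $U_\beta$ is avoided. If $\beta<\zeta$, then
$y_\zeta{\restriction}n_k\ne y_\beta{\restriction}n_k$ for almost all
$k$, so $V_\beta$ is avoided. If $\beta=\zeta$, then the displayed
equations show that $\xi\in V_\zeta$.
\end{proof}

The complement of each $[y_\zeta{\restriction}n]$ is avoided as well. By
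Lemma~\ref{base}, so is the complement of every neighborhood of $K(i)$.
This is true for each $i<r$, so every neighborhood of $K$ in $X_g^r$
contains some $H^k_l$. All of the $H^k_l$ are subsets of $\delta$, and
$\delta\le\min K$. Thus $K$ is as required in Lemma~\ref{criterion}.
\end{proof}

\end{document}
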